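\documentclass[10pt,leqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[inner=3cm,outer=3cm,bottom=4cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\sH{{\mathscr H}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ct{\mathbin{\widehat{\otimes}}}
\def\eps{\varepsilon}
\def\pf{{\mathbf p}}
\def\perf{{\mathrm{perf}}}
\def\inn{{\mathrm{in}}}
\def\out{{\mathrm{out}}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
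\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Deperfection of smooth perfectoid curves]{Deperfection of smooth perfectoid curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Berkovich curves, profile function, field of norms, perfectoid spaces, cohomological smoothness}

\begin{abstract}
We prove that the tilt of every cohomologically smooth perfectoid space of dimension one over an algebraically closed field is locally the perfection of a smooth rigid curve. In particular such a space is locally \'etale over the perfectoid disc, and its smoothness does not depend on the prime $\ell$.

The proof uses profiles of finite morphisms of Berkovich curves to construct a field of norms at each point of type 2, and then glues approximate coordinates of these fields.

Finally, we show that the rigid curve is locally unique up to Frobenius, so that the only obstruction to its global existence is a topological $\Z$-covering.
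\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article applies the ramification theory of Berkovich curves to infinite covers, and through them to perfectoid spaces of dimension one.

Let us recall the finite theory. A finite morphism $f:Y\to X$ of curves has a \emph{profile} at each type 2 point $y$, which records how $f$ changes radii in a generic disc attached to $y$. M. Temkin \cite{TeMu} identified it with the Herbrand function of $\sH(y)/\sH(f(y))$. V. Bojkovi\'c \cite{Boj} showed that its break-points cut the extension into a canonical tower, and glued the resulting local factorizations of $f$ under a uniformity hypothesis. For local fields, such towers are the input of the theory of Fontaine and Wintenberger \cite{Win}, which attaches a \emph{field of norms} to an arithmetically profinite extension. For a strictly arithmetically profinite extension, the tilt of the completion is the completed perfection of the field of norms. The geometric form of this theory should answer the following question: \emph{which perfectoid spaces have a tilt that is the perfection of a smooth curve?}

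The question is tied to the meaning of smoothness for perfectoid spaces, for which two notions are in use. The first asks the space to be locally \'etale over a perfectoid polydisc or torus; see for instance \cite{Vez}. The second is P. Scholze's $\ell$-cohomological smoothness \cite{Dia}, which asks for Poincar\'e duality in \'etale cohomology with $\F_\ell$-coefficients. The first implies the second. It is the second that one can check in examples, by the Jacobian criterion of Fargues and Scholze \cite{FS}. In this way A. Ivanov and J. Weinstein \cite{IW} determined the cohomologically smooth locus of the infinite-level modular curve. A condition on $\ell$-torsion sheaves does not visibly produce any coordinate, but we prove that in dimension one it does.

\begin{thm}\label{thm: main}
Let $C$ be a complete, algebraically closed, nontrivially valued non-archimedean field of residue characteristic $p>0$, and let $S$ be a separated perfectoid space over $\Spa(C,C^\circ)$. The following are equivalent.
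\begin{enumerate}
\item $S$ is $\ell$-cohomologically smooth of pure dimension one for some prime $\ell\ne p$.
\item The same holds for every prime $\ell\neq p$.
\item $S$ is locally \'etale over the perfectoid disc $\Spa C\langle T^{1/p^\infty}\rangle$.
\item $S^\flat$ is locally the completed perfection of a smooth rigid curve over $C^\flat$.
\end{enumerate}
When they hold, there is a canonical presentation $S^\flat=Y^\perf/\Z$, where $Y$ is a smooth rigid curve, $Y^\perf\to S^\flat$ is a topological covering with group $\Z$, and the generator of $\Z$ identifies $Y$ with its Frobenius twist. The space $S^\flat$ is the perfection of a smooth rigid curve if and only if this covering is trivial.
\end{thm}

``Locally'' refers to the analytic topology. The space $S$ is not assumed to come from a tower, a group action or a moduli problem. The covering can be nontrivial (Example \ref{exa: mirror}). As a consequence of the theorem, a connected quasi-compact $S$ as in (1) with $H^1(S,\F_\ell)=0$ is the perfectoid closed disc or the perfectoid projective line (Corollary \ref{cor: genus zero}). The theorem is special to dimension one: for odd $p$, the perfection of $\A^2/\{\pm1\}$ is $\ell$-cohomologically smooth for odd $\ell\ne p$ but not for $\ell=2$.

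In Section \ref{sec: fields} we work with one valued field. We show that a perfect field is the completed perfection of a field of type 2 if its geometric base changes are one-dimensional and suitably locally connected (Theorem \ref{thm: norms}). Local connectedness plays the role of arithmetic profiniteness, and the limiting process is modeled on \cite{Win}; see \cite{Scholl} for an earlier field of norms with imperfect residue field. We must also exclude the phenomenon found by K. Kedlaya and M. Temkin \cite{KT}, that completed algebraic closures of one-dimensional fields can be properly nested. The field of type 2 is unique up to Frobenius, in analogy with Kedlaya's theorem on automorphisms of perfect power series rings \cite{Ked}. A function therefore has a \emph{defect}, namely its distance to this subfield.

In Section \ref{sec: curves} we check that the residue fields of a cohomologically smooth perfectoid curve satisfy these hypotheses, and we study the boundaries of its affinoids. The idea of deriving the structure of a curve from the finiteness of its cohomology appears, for Berkovich curves, in the work of A. Ducros \cite{Duc}.

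The main difficulty is to pass from a point to a neighborhood. Functions of arbitrarily small defect exist near a given point, but their domains shrink as the defect decreases. In Section \ref{sec: approximation} we show that a small defect stays small along an initial segment in each direction, which replaces the continuity of the profile. In Section \ref{sec: deperfection} we glue such functions along circles to obtain functions of arbitrarily small defect on a fixed affinoid, first for discs and then in general, and we pass to the limit. This passage from local to global follows the pattern of \cite{Boj}. As in the lifting theorem of U. Brezner and M. Temkin \cite{BT}, the target curve is reglued in the process.

\section{Fields of norms at points of type 2}\label{sec: fields}

From now on $k$ is a complete, algebraically closed, nontrivially valued field of characteristic $p$, with a fixed lift $\wt k\subset k^\circ$ of its residue field. We call $k$ \emph{large} if it is spherically complete and $|k^\times|=\R_{>0}$. Every $k$ has a large extension. We write $A^\perf$ for the completed perfection of a uniform Banach algebra $A$, and similarly for rigid spaces, which we regard as adic spaces. The letter $q$ denotes a power of $p$, and $A^q$ is the subring of $q$-th powers. The closed disc $D(c,\rho)$ has Gauss point $\eta_{c,\rho}$.

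\subsection{Generic discs}

\subsubsection{}
A \emph{field of type 2} is a valued field $K$ isomorphic over $k$ to $\sH(y)$, for a type 2 point $y$ of a curve. A \emph{coordinate} of $K$ is an element $u\in K^\circ$ such that $\wt K$ is finite and separable over $\wt k(\wt u)$. We use the following standard facts; see \cite[Section 6.3]{TeSt}. The field $K$ is stable, so a finite extension $E$ is of type 2 and $[E:K]=[\wt E:\wt K]$. It is unramified over $\wh{k(u)}$, and hence $K\simeq\wt K\ct_{\wt k}k$. Hensel's lemma then gives:

\begin{itemize}
\item[(H)] If $K\subset L$ with $L$ complete, and $u'\in L$ satisfies $|u'-u|<1$, there is a unique $k$-embedding $\iota:K\to L$ with $\iota(u)=u'$ and $|\iota f-f|\le |u'-u|\cdot|f|$ for all $f$. If $u'$ lies in a subfield $K'$ of type 2 with $\wt K'=\wt K$, then $\iota(K)=K'$.
\end{itemize}

\subsubsection{}
Let $L$ be a complete extension of $k$ and let $\Omega\supset L$ be complete and algebraically closed. For $f\in L$ put $\Delta f=f\otimes1-1\otimes f\in L\ct_k\Omega$, and let
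$$
D_L=\{|\Delta f|<1\text{ for all }f\in L^\circ\}\subset\cM(L\ct_k\Omega).
$$
If $K$ is of type 2 with coordinate $u$, then $v=\Delta u$ identifies $D_K$ with the open unit disc over $\Omega$. This is the \emph{generic disc}, and we put $D_K(\rho)=\{|v|\le\rho\}$. The spaces $D_K$ and $D_{K^\perf}$ coincide. Taking roots and limits in Taylor's formula gives, for $f\in K^\perf$,
\begin{equation}\label{eq: taylor}
\Delta f=\sum_{\alpha\in\Z[1/p],\ \alpha>0}\partial_\alpha f\cdot v^\alpha,\qquad \partial_\alpha f\in K^\perf,\quad|\partial_\alpha f|\le|f|.
\end{equation}
The terms tend to zero uniformly on each $D_K(\rho)$.

Let $E/F$ be a finite, residually purely inseparable extension of fields of type 2. Then $D_E$ is the whole preimage of $D_F$, and $D_E\to D_F$ is finite of degree $[E:F]$. It maps $D_E(\rho)$ onto $D_F(\pf_{E/F}(\rho))$, where
$$
\pf_{E/F}(\rho)=\max_{n\ge1}|\partial_nu_F|\,\rho^n
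$$
and $u_F$ is a coordinate of $F$. Moreover $D_E(\rho)$ is a connected component of the preimage of that disc. The function $\pf_{E/F}$ is the profile of \cite{TeMu}. It is an increasing bijection of $[0,1]$, it is transitive in towers, and the formula shows that
\begin{equation}\label{eq: profile}
\rho^{[E:F]}\le\pf_{E/F}(\rho),\qquad\pf_{E/F}(\rho^{1/2})\le\pf_{E/F}(\rho)^{1/2}.
\end{equation}

\begin{lemma}\label{lem: connected}
Let $K$ be of type 2, let $0<r<1$, and let $x\in K^{\perf,\circ}$ have the same reduction as a coordinate of $K$. If $\{|\Delta x|\le r\}\subset D_K$ is connected, then $\dist(x,K)\le r^{1/2}$.
\end{lemma}
\begin{proof}
The field $K^\perf$ is the completed orthogonal sum of the spaces $Ku^\alpha$, for $\alpha\in[0,1)\cap\Z[1/p]$. In particular distances to $K$ are attained. For $j\ge1$ the operator $\partial_{p^{-j}}$ is $K$-linear, and it sends $u^\alpha$ to $a_ju^{\alpha-p^{-j}}$, where $a_j$ is the $j$-th digit of $\alpha$ in base $p$. Hence
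$$
\dist(x,K)=\max_{j\ge1}|\partial_{p^{-j}}x|.
$$
We have $|\partial_1x|=1$, and $|\partial_\alpha x|<1$ for $\alpha<1$. Put $\rho=\max_{\alpha<1}|\partial_\alpha x|^{1/(1-\alpha)}<1$, and suppose that $\rho>r$. On $D_K(\rho)$ approximate \eqref{eq: taylor} within $r$ by a finite partial sum. This is a polynomial in some $v^{1/q}$ with at least two dominant terms at radius $\rho$, so it has a zero of absolute value $\rho$. This zero and the origin lie in $\{|\Delta x|\le r\}$. They are separated by $\eta_{0,\rho}$, where $|\Delta x|=\rho>r$. This contradicts connectedness. Thus $\rho\le r$, and $|\partial_{p^{-j}}x|\le r^{1-p^{-j}}\le r^{1/2}$.
\end{proof}

\begin{defn}
A \emph{level} of a complete perfect field $L\supset k$ is a subfield $K$ of type 2 such that $L=K^\perf$.
\end{defn}

\begin{lemma}\label{lem: levels}
If $K$ is a level of $L$, then the levels of $L$ are the fields $K^{p^n}$, $n\in\Z$.
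\end{lemma}
\begin{proof}
Let $K'$ be a level. Two function fields of $\wt k$-curves with the same perfection differ by a power of Frobenius, so we may assume $\wt K'=\wt K$. If $x$ is a coordinate of $K'$, then $\{|\Delta x|\le r\}\subset D_{K'}=D_L=D_K$ is connected for every $r$. Lemma \ref{lem: connected} gives $x\in K$, and (H) gives $K'=K$.
\end{proof}

Suppose that $L$ has a level and that $x\in L^\circ$ has $\wt x\notin\wt k$. There is then exactly one level $K$ such that $\wt x$ is a separating element of $\wt K$. We call $\eps(x)=\dist(x,K)<1$ the \emph{defect} of $x$, and we put $\eps(ax)=\eps(x)$ for $a\in k^\times$. Note that $\eps(1/x)=\eps(x)$ and $\eps(x^p)=\eps(x)^p$.

\subsection{Existence of levels}

In this subsection $k$ is large, $L$ is a complete perfect extension of $k$, and $\Omega\supset L$ is large. For a tuple $t=(t_1,\dots,t_d)$ in $L^\circ$ and $0<r<1$ put
$$
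Z_L(t,r)=\{|\Delta t_i|\le r\text{ for all }i\}\subset\cM(L\ct_k\Omega).
$$
We often use that $\cM(L\ct\Omega)\to\cM(F\ct\Omega)$ is surjective for a complete subfield $k\subset F\subset L$.

\begin{thm}\label{thm: norms}
Suppose that $\wt L$ has transcendence degree one over $\wt k$, and that
\begin{enumerate}
\item[(a)] $Z_L(x,r)$ has finitely many connected components whenever $x\in L^\circ$, $\wt x\notin\wt k$ and $0<r<1$;
\item[(b)] for every $s\in\cM(L\ct\Omega)$, the field $\wt{\sH(s)}$ has transcendence degree at most one over $\wt\Omega$.
\end{enumerate}
Then $L$ has a level.
\end{thm}

We start with two lemmas.

\begin{lemma}\label{lem: sep degree}
If $\wt t$ is a transcendence basis of $\wt L/\wt k$, then the separable degree of $\wt L$ over $\wt k(\wt t)$ is at most the number of connected components of $Z_L(t,r)$.
\end{lemma}
\begin{proof}
A separable subextension of degree $e$ lifts to an unramified extension $F\subset L$ of $\wh{k(t)}$. A formally \'etale cover splits over a residue polydisc, so $Z_F(t,r)$ is a disjoint union of $e$ polydiscs. The space $Z_L(t,r)$ surjects onto it.
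\end{proof}

For $x\in L^\circ$ with $\wt x\notin\wt k$, let $L_x$ be the completion of the algebraic closure of $\wh{k(x)}$ in $L$.

\begin{lemma}\label{lem: tower}
Under the hypotheses of Theorem \ref{thm: norms}, the field $L_x$ has a level.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: sep degree}, the maximal unramified extension $F$ of $\wh{k(x)}$ in $L$ is finite. For a finite separable extension $E\subset L$ of $F$, let $N_E(r)$ be the number of components of the preimage of $D_F(r)$ in $D_E$. It increases with $E$ and is bounded by (a). Choose $r_n\downarrow0$ and an increasing sequence $E_n$ with $N_{E_n}(r_n)$ maximal. Put $q_n=[E_n:F]$ and $\rho_n=\pf_{E_n/F}^{-1}(r_n)$, and let $u_n$ be a coordinate of $E_n$. By maximality,
\begin{equation}\label{eq: stays connected}
\text{the preimage of $D_{E_n}(\rho_n)$ in $D_E$ is connected whenever $E\supset E_n$.}
\end{equation}
The $E_n$ exhaust the separable closure of $F$ in $L$. Indeed, for a given $E$ the \'etale cover $D_E\to D_F$ splits over $D_F(r_n)$ when $n$ is large. Then $D_{EE_n}\to D_{E_n}$ splits over $D_{E_n}(\rho_n)$, so $EE_n=E_n$ by \eqref{eq: stays connected}.

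The field $E_{n+1}^{q_{n+1}/q_n}$ has residue field $\wt E_n$. By \eqref{eq: stays connected} and Lemma \ref{lem: connected}, $u_n$ lies within $\rho_n^{1/2}$ of it. So (H) gives an isomorphism $\lambda_n$ of $E_n$ onto this field with $|\lambda_nf-f|\le\rho_n^{1/2}|f|$. Put $K_n=E_n^{q_n}$ and $\sigma_n=\rho_n^{q_n}$. Then $\lambda_n$ maps $K_n$ onto $K_{n+1}$, and
$$
|\lambda_nf-f|\le\sigma_n^{1/2}|f|\qquad(f\in K_n).
$$
The first inequality in \eqref{eq: profile} gives $\sigma_n\le r_n$. It also gives $\rho_{n+1}^{q_{n+1}/q_n}\le\pf_{E_n/F}^{-1}(r_{n+1})\le\rho_n$, that is, $\sigma_{n+1}\le\sigma_n$. The maps $\lambda_m\circ\dots\circ\lambda_n$ therefore converge to an embedding $K_n\to L_x$ that moves $f$ by at most $\sigma_n^{1/2}|f|$. Its image $K$ is of type 2 and does not depend on $n$.

Taking $q_n$-th roots, we get $\iota_n:E_n\to K^{1/q_n}$ with $|\iota_nf-f|\le\rho_n^{1/2}|f|$. Thus $\iota_n$ is an $\Omega$-point of $D_{E_n}(\rho_n^{1/2})$. For $m\le n$ and $f\in E_m^\circ$, the second inequality in \eqref{eq: profile} gives
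$$
|\iota_nf-f|\le\pf_{E_n/E_m}(\rho_n^{1/2})\le\pf_{E_n/E_m}(\rho_n)^{1/2}=\pf_{E_m/F}^{-1}(r_n)^{1/2}.
$$
The right side tends to zero as $n\to\infty$. Hence every $E_m$ lies in $K^\perf$, and $L_x=K^\perf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: norms}]
Fix $x$ as above; we show that $L=L_x$. Let $f\in L^\circ$, and put $y=x+cf$ with $c\in k$ and $0<|c|<1$. For $a\in\Omega$ let $\Omega_a\subset\Omega$ be the completed algebraic closure of $k(a)$. The absolute Galois group of $L$ surjects onto that of $L_x$, so the Ax--Sen--Tate theorem \cite{Ax} gives $L\cap\Omega_x=L_x$. Likewise $L\cap\Omega_y=L_y$. It suffices to prove $y\in\Omega_x$, and we suppose the contrary.

Let $w\in\A^{2,\mathrm{an}}_k$ be the point defined by $(x,y)$, and let $\Sigma$ be its fiber in $\A^{2,\mathrm{an}}_\Omega$. For $(a,b)\in\Sigma(\Omega)$ the number $\rho=\dist(b,\Omega_a)>0$ depends only on $w$. If $|b'-b|<\rho$, then $(a,b')\in\Sigma$, as one sees by factoring polynomials in the second variable over $\Omega_a$.

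Suppose that $x\notin\Omega_y$. The same argument then applies to the first variable, so $\Sigma$ contains the $\Omega$-points of a closed bidisc. Being closed, it contains the Gauss point of this bidisc. That point lifts to $\cM(L\ct\Omega)$, which contradicts (b).

Hence $x\in L_y$, and $L_y=K^\perf$ for some $K$ of type 2 by Lemma \ref{lem: tower}. The point of $\Sigma$ with coordinates $(x,\eta_{y,\rho/2})$ lifts to a point $s\in\cM(K^\perf\ct\Omega)$. It is not an $\Omega$-point, and $\Delta x$ vanishes at it. Since $|\Delta y(s)|<1$, it lies in a residue disc of the curve with residue function field $\wt K$, base changed to $\Omega$. As $\Omega$ is large, $s$ is the Gauss point of a closed disc centered at an $\Omega$-point, that is, at an embedding $\iota:K^\perf\to\Omega$. The expansion of $x\otimes1$ at this center has coefficients $\iota(\partial_\alpha x)$, so all $\partial_\alpha x$ vanish. This is impossible, because $\wt x\notin\wt k$.
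\end{proof}

\section{Smooth perfectoid curves}\label{sec: curves}

\subsection{Preliminary results}

\subsubsection{}
Fix a prime $\ell\neq p$ and put $\Lambda=\F_\ell$. Cohomology is \'etale, with coefficients in $\Lambda$ unless others are shown.

\begin{defn}
A \emph{smooth perfectoid curve} over $k$ is a separated perfectoid space $S$ which is $\ell$-cohomologically smooth over $\Spa(k,k^\circ)$ in the sense of \cite[Definition 23.8]{Dia}, and whose dualizing complex is $\omega[2]$ for a local system $\omega$ of rank one.
\end{defn}

An \emph{affinoid} of $S$ is an affinoid perfectoid open subspace $U=\Spa(R,R^+)$. We write $\overline U$ for its canonical compactification, the space of all continuous valuations of $R$ that are bounded by $1$ on $k^\circ$. We use the following results of \cite[Sections 14, 18, 19 and 21--25]{Dia}.
\begin{itemize}
\item[(S1)] Open subspaces and algebraically closed base changes of $S$ are smooth perfectoid curves, and $S\to\Spa k$ is universally open. The map $j:U\to\overline U$ is an open immersion, $R\Gamma_c(U,-)=R\Gamma(\overline U,j_!-)$, and $H^*(\overline U)=H^*(U)$. The transcendence degrees of the fields $\wt{\sH(z)}$ over $\wt k$ are bounded on $U$.
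\item[(S2)] For a local system $\cL$ on $U$, the spaces $H^i(U,\cL)$ and $H_c^{2-i}(U,\cL^\vee\otimes\omega)$ are finite and dual to each other. In particular, quasi-compact open subsets have finitely many connected components.
\item[(S3)] If $\pi$ is a quasi-compact $\ell$-cohomologically smooth morphism, then $R\pi_!R\pi^!\Lambda$ is constructible and commutes with base change. If the trace $R\pi_!R\pi^!\Lambda\to\Lambda$ is an isomorphism, as it is for a relative closed disc, then by adjunction $\pi^*$ is an isomorphism on cohomology.
\item[(S4)] Cohomology commutes with cofiltered limits of affinoid perfectoid spaces, and is invariant under extension of the algebraically closed base field.
\end{itemize}
The almost vanishing of $H^1(U,\cO^+)$ \cite[Proposition 6.14]{Perf} is used in the following form.
\begin{itemize}
\item[(S5)] Let $U$ be covered by finitely many quasi-compact open sets $U_i$, and let $f_i\in\cO(U_i)$. If each $f_i-f_j$ has spectral norm less than $\delta$ on $U_i\cap U_j$, then there is $f\in R$ such that each $f-f_i$ has spectral norm less than $\delta$ on $U_i$.
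\end{itemize}

\subsubsection{}
\emph{Until Subsection \ref{ssec: global} the field $k$ is large}, and $U=\Spa(R,R^+)$ denotes an affinoid of a smooth perfectoid curve $S$. For a quasi-compact open $V$, we write $\cM(V)$ for the compact Berkovich space of its rank one points, and $|f|$ for the spectral norm. We put $\partial U=\overline U\setminus U$. The rank one generizations of the points of $\partial U$ are the \emph{boundary vertices} of $U$.

\begin{lemma}\label{lem: boundary}
Let $V\subset U$ be quasi-compact and open, and let $f\in R$.
\begin{enumerate}
\item If $\rho>0$ and $f$ is bounded by $\rho$ on $\cM(V)$, then it is bounded by $\rho$ on $V$. In particular $R^+=R^\circ$.
\item Suppose that $V$ is connected and $f$ is not constant on $V$. Let $D(c,\sigma)$ be the smallest closed disc containing $f(\cM(V))$. Then $f(z)=\eta_{c,\sigma}$ for some $z\in\cM(V)$. Each such $z$ has a specialization $\xi\in\overline U$ with $|(f-c)(\xi)|>\sigma$, and $\xi\notin V$.
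\item If $U$ is connected, then $\partial U\ne\emptyset$, the spectral norm of $f$ is attained at a boundary vertex, and $H^i(U)=0$ for $i\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The set $\{(s,a):|f(s)-a|\le\rho/2\}\subset V\times\A^1$ has open image in $\A^1$ by (S1). This image contains $f(V)$, and its rank one points lie in $D(0,\rho)$. Every neighborhood of a point outside $D(0,\rho)$ contains a rank one point outside $D(0,\rho)$. So the image lies in $D(0,\rho)$.

(2) The smallest disc exists by spherical completeness. If the compact connected set $f(\cM(V))$ missed $\eta_{c,\sigma}$, it would lie in a smaller closed disc. For $a\in k$ with $|a|=\sigma$, take $\xi$ to be given by a valuation of $\wt{\sH(z)}/\wt k$ at which the reduction of $(f-c)/a$ has a pole. By (1), $\xi\notin V$.

(3) We have $R\neq k$, since the dualizing complex of a point lies in degree zero. The first two assertions now follow from (2). A nonzero element of $H^0_c(U,\omega)$ would have support $U$, closed in $\overline U$. This is impossible since $\partial U\ne\emptyset$. The last assertion follows by duality.
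\end{proof}

\begin{lemma}\label{lem: runge}
If $U'\subset U$ is a Weierstrass domain, then $H^1(U)\to H^1(U')$ is surjective.
\end{lemma}
\begin{proof}
By induction we may assume that $U'=\{|t|\le1\}$. By duality it suffices to show that $H^0_c(U,\omega|_{U\setminus U'})=0$. The support $\Sigma$ of a nonzero section is closed in $\overline U$ and open in $U\setminus U'$. So $\Sigma=O\setminus U'$ for a quasi-compact open $O\subset U$. By Lemma \ref{lem: boundary}(1), the maximum $\rho$ of $|t|$ on $\cM(O)$ exceeds $1$. Choose $1<\rho'<\rho$, and let $V\subset\Sigma$ be a component of $O\cap\{|t|\ge\rho'\}$ on which $|t|$ attains the value $\rho$.

If $z\in\cM(V)$ and $|t(z)|=\rho$, then every specialization of $z$ in $\overline U$ lies in $\Sigma$, and therefore in $V$. By Lemma \ref{lem: boundary}(2), $t$ is constant on $V$. But then $V$ is open and closed in $\overline U$, which contradicts Lemma \ref{lem: boundary}(3).
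\end{proof}

\subsection{Residue fields and cells}

A point $z$ is \emph{classical} if $\sH(z)=k$. Since $k$ is large, every other rank one point has $\wt{\sH(z)}\ne\wt k$.

\begin{thm}\label{thm: residue fields}
If $z\in\cM(U)$ is not classical, then $\sH(z)$ has a level. For $f\in R$, the fiber of $f$ over a type 2 point of $\A^1$ is finite.
\end{thm}
\begin{proof}
Let $d\ge1$ be the maximal transcendence degree of the fields $\wt{\sH(z)}/\wt k$, for $z\in\cM(U)$. Let $t=(t_1,\dots,t_d)$ be functions on an affinoid $U'\subset U$, and let $\Phi\subset\cM(U')$ be the fiber of $t$ over the Gauss point $\gamma$ of the unit polydisc.

The space $\Phi$ is totally disconnected. Otherwise some function would map a connected subset of $\Phi$ onto a connected subset of $\A^{1,\mathrm{an}}_{\sH(\gamma)}$ with more than one point. Such a subset contains an arc, hence a point of type 2, contrary to the choice of $d$.

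Let $z\in\Phi$, put $L=\sH(z)$, and let $\Omega\supset L$ be large. The affinoid $\{|t_i-t_i(z)|\le r\}$ of $U'_\Omega$ has finitely many components. Its Berkovich space maps onto $\Phi$, with fiber $Z_L(t,r)$ over $z$. So $\Phi$ is finite and $Z_L(t,r)$ has finitely many components. By Lemma \ref{lem: sep degree}, $\wt L$ is the perfection of a function field in $d$ variables.

It follows that $H^d(\wt L)\ne0$: the symbol of a regular system of parameters at a smooth point of a model has nonzero iterated residue. The value group of $L$ is divisible, so its inertia group is pro-$p$ and $H^d(L)\neq0$. We can choose $t$ with $\Phi\ne\emptyset$, so (S4) and Lemma \ref{lem: boundary}(3) give $d=1$.

The preceding discussion thus applies to every non-classical $z$. It gives the finiteness of fibers. It also gives hypothesis (a) of Theorem \ref{thm: norms}, because an element of $L^\circ$ lies within $r$ of a function defined near $z$. Hypothesis (b) is the equality $d=1$ for $U_\Omega$.
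\end{proof}

We write $\eps_z$ for the defect in $\sH(z)$. By the theorem, the remaining points of $\overline U$ have rank two. They are the pairs $\xi=(z,P)$, where $P$ is a closed point of the projective residue curve of a level of $\sH(z)$. We write $|f(\xi)|=\rho^+$ or $\rho^-$ when $|f(\xi)|$ is infinitesimally larger or smaller than the real number $\rho$.

\begin{defn}
A \emph{cell} is a connected affinoid $U\subset S$ with $H^1(U)=0$.
\end{defn}

\begin{lemma}\label{lem: cells}
\begin{enumerate}
\item For every affinoid $U$, the set $\partial U$ is finite.
\item Every classical point lies in a cell. The components of a Weierstrass domain in a cell are cells.
\item A cell has exactly one boundary point $(z,\infty)$, and the residue curve at $z$ is rational.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The closed set $\partial U$ has no proper specializations, so it is profinite. By (S2), $H^0(\overline U,\Lambda/j_!\Lambda)$ is finite. This is the space of locally constant functions on $\partial U$.

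(2) Weierstrass domains form a basis of neighborhoods of a classical point. By (S2) and (S4), the map $H^1(U)\to H^1(U')$ is zero for a small one. Both assertions follow from Lemma \ref{lem: runge}.

(3) The group $H^1(\overline U,\Lambda/j_!\Lambda)$ injects into $H^2_c(U)$, which has dimension at most one. It is the sum of the groups $H^1$ of the henselized fields at the boundary points. Each of these is nonzero by Kummer theory, since the value group has the quotient $\Z[1/p]$. So there is one boundary point.

The spectral norm of $R$ is therefore the absolute value at $z$, and $\wt R=R^\circ/R^{\circ\circ}$ has fraction field $\wt{\sH(z)}$. Choose a finitely generated $\wt k$-algebra $B\subset\wt R$ whose fraction field is the residue field of a level. If the residue curve has positive genus, it carries a nontrivial $\Lambda$-torsor. Its restriction to the normalization of $\Spec B$ comes from $\Spec B$, because normalization of a curve is surjective on $H^1$. Pull it back to $\wt R$ and lift it to $R^\circ$. The resulting torsor on $U$ is nontrivial at $z$, a contradiction.
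\end{proof}

\section{Approximation by rigid curves}\label{sec: approximation}

\subsection{Elementary curves}

\subsubsection{}
Let $B$ be an integral \'etale $\wt k[T]$-algebra with $B/TB=\wt k$, and let $Y_0$ be the affinoid curve with algebra $B\ct_{\wt k}k$. It has one Shilov point $y_0$. On each residue disc $T$ is a coordinate, which we use to measure radii; the radius of $y_0$ is $1$. For $0\le\rho\le1$ we call
$$
Y=Y_\rho=\{|T|\ge\rho\}\subset Y_0
$$
an \emph{elementary curve}. Its boundary vertices are $y_0$ and, if $0<\rho<1$, the point $y_1=\eta_{0,\rho}$. The closed unit disc and the unit circle $\{|T|=1\}$ are elementary.

Put $A=\cO(Y)$ and $K_Y=\prod_i\sH(y_i)=\wt K_Y\ct k$. There is an orthogonal decomposition
\begin{equation}\label{eq: complement}
K_Y=A\oplus N,\qquad N=\wt N\ct k,
\end{equation}
where $\wt N$ is any complement of $\wt A$ in $\wt K_Y$. For $\rho\in\{0,1\}$ this is clear, since $A=\wt A\ct k$. Otherwise choose $a\in k$ with $|a|=\rho$. Then $A=\cO(Y_0)\oplus\wh\bigoplus_{n\ge1}k(a/T)^n$, and $\wt A$ is the ring of the nodal curve obtained by joining $\Spec B$ and an affine line. Thus $A$ is the image of a linear map $\wt A\ct k\to K_Y$ that differs from the inclusion by an operator of norm at most $\rho$. This gives \eqref{eq: complement}.

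Let $\varphi:U\to Y_0$ be a morphism, and let $f\in R$ satisfy $|f-\varphi^*T|\le\theta<1$. By \'etaleness there is a unique $\varphi_f:U\to Y_0$ with $\varphi_f^*T=f$ and $|\varphi_f^*b-\varphi^*b|\le\theta$ for all $b\in B$.

\begin{defn}
Let $U$ be connected. A morphism $\varphi:U\to Y$ is an \emph{approximation} if
\begin{enumerate}
\item its extension to $\overline U$ maps $\partial U$ outside $Y$;
\item each boundary vertex $y_i$ has a unique preimage $z_i$, and $\wt{\sH(z_i)}/\wt{\sH(y_i)}$ is purely inseparable.
\end{enumerate}
Its \emph{levels} are the levels $K_i\subset\sH(z_i)$ with $\wt K_i=\wt{\sH(y_i)}$, and its \emph{defect} is $\eps(\varphi)=\max_i\eps_{z_i}(\varphi^*T)$.
\end{defn}

The $z_i$ are then the boundary vertices of $U$, so $R$ embeds isometrically in $\prod\sH(z_i)$. We put $K=\prod K_i$.

\begin{lemma}\label{lem: approximation}
If $\varphi$ is an approximation and $f\in R^\circ$, there is $a\in A^\circ$ with
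$$
|f-\varphi^*a|\le\max\big(\eps(\varphi),\dist(f,K)\big).
$$
If $\eps(\varphi)=0$, then $\varphi$ induces an isomorphism $U\simeq Y^\perf$.
\end{lemma}
\begin{proof}
We first show that $\wt R\cap\wt K=\wt A$. Since $R^+=R^\circ$, an element of $\wt R\cap\wt K$ is regular at every $P$ with $(z_i,P)\in U$. So it lies in the normalization of $\wt A$. This suffices unless $\wt A$ is nodal. In that case $\wt A$ has codimension one in its normalization, which contains a nontrivial idempotent. But $\wt R$ has none, because $U$ is connected.

Let $\delta$ be the right side of the inequality. By (H) there is an isomorphism $\iota:K_Y\to K$ with $|\iota g-\varphi^*g|\le\eps(\varphi)|g|$. Write an element of $K$ nearest to $f$ as $\iota(a+\nu)$, with $a\in A^\circ$ and $\nu\in N$. Then $|f-\varphi^*a-\iota\nu|\le\delta$. If $|\nu|>\delta$, then $f-\varphi^*a$, rescaled to norm one, reduces to a nonzero element of $\wt N\cap\wt R$. This is impossible, so $|\nu|\le\delta$.

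Suppose $\eps(\varphi)=0$. Applying the inequality to $f^q$ gives $\dist(f,(\varphi^*A)^{1/q})\le\dist(f,K^{1/q})$, which tends to zero with $1/q$. So $R=A^\perf$.
\end{proof}

\begin{lemma}\label{lem: limit}
If there are approximations $U\to Y$ of arbitrarily small defect, all with the same levels, then there is one of defect zero with these levels.
\end{lemma}
\begin{proof}
Choose $0<\theta<1$, with $\theta<\rho$ if $\rho>0$. Take an approximation $\varphi$ of defect at most $\theta$, and put $x_0=\varphi^*T$. Suppose that $x_n\in R^\circ$ satisfies $\dist(x_n,K)\le2^{-n}\theta$. Take an approximation $\psi$ of defect at most $2^{-n-1}\theta$. Lemma \ref{lem: approximation} gives $x_{n+1}\in\psi^*A^\circ$ with $|x_{n+1}-x_n|\le2^{-n}\theta$, and $\dist(x_{n+1},K)\le2^{-n-1}\theta$ by (H). The limit $x$ lies in $R\cap K$ and $|x-x_0|\le\theta$. Hence $\varphi_x$ is an approximation of defect zero.
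\end{proof}

\subsection{Continuity of the defect}

Let $\varphi:U\to Y_0$ be any morphism, put $x=\varphi^*T$, and let $0<r<1$. Two points of $Y_0$ with values in the same field are \emph{$r$-close} if the values of each $b\in B$ at them differ by at most $r$. Let $Z\subset U\times Y_0^\perf$ be the rational subset of pairs $(s,y)$ such that $\varphi(s)$ and $y$ are $r$-close. By \'etaleness, $Z\to U$ is a relative closed perfectoid disc. The other projection $\pi:Z\to Y_0^\perf$ is quasi-compact and $\ell$-cohomologically smooth. Let $G_r\subset Y_0$ be the set of points at which the trace of $\pi$ is an isomorphism on stalks. It is constructible by (S3).

\begin{lemma}\label{lem: good locus}
\begin{enumerate}
\item If $W\subset G_r$ is a quasi-compact open set which is stable under $r$-closeness, then $H^*(\varphi^{-1}W)\simeq H^*(W)$.
\item A type 2 point $y\in G_r$ of radius $\sigma\in(r,1)$ has a unique preimage $z$. The field $\sH(z)$ has a level $K$ with $\wt K=\wt{\sH(y)}$, and $\dist(x,K)\le(r\sigma)^{1/2}$.
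\item Suppose that $y_0$ has a unique preimage $z$, that the residue extension is purely inseparable, and that $\eps_z(x)<r$. Then $G_r$ contains $y_0$ and the image of every specialization $\xi\in U$ of $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $\pi^{-1}W$ is a relative disc over $\varphi^{-1}W$. Apply (S3) to both projections.

(2) Write $y=\eta_{c,\sigma}$ in its residue disc, and put $w=(x-c)/a$ with $|a|=\sigma$. The geometric fiber of $\pi$ over $y$ is nonempty and connected. Since $r<\sigma$, it maps onto the finite set $\varphi^{-1}(y)$. So this set is a point $z$, and the fiber is $Z_{\sH(z)}(w,r/\sigma)$. By Lemma \ref{lem: sep degree} the residue extension is purely inseparable, so the fiber lies in the generic disc. Lemma \ref{lem: connected} gives $\eps_z(w)\le(r/\sigma)^{1/2}$.

(3) Put $y=\varphi(\xi)$, and let $\bar y=\Spa(\Omega,\Omega^+)$ be a geometric point over $y$. A point $r$-close to a point over $y$ or $y_0$ lies over the same point of $Y_0$. Hence $Z_{\bar y}$ lies over $\{\xi,z\}$. It is therefore the open subspace of $\Spa(\sH(z),\sH(\xi)^+)\times\bar y$ defined by $|\varphi^*b-b(\bar y)|\le r$, for $b\in B$.

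By (H) there is an isomorphism $\iota$ of $\sH(y_0)$ onto a level of $\sH(z)$ with $|\iota b-\varphi^*b|<r$. We may replace $\varphi^*$ by $\iota$ in these inequalities. But $\iota$ identifies $\Spa(\sH(z),\sH(\xi)^+)$ with the localization of $Y_0^\perf$ at $y$. So $Z_{\bar y}$ is isomorphic to the locus in $Y_0^\perf\times\bar y$ of points $r$-close to $\bar y$. This is a relative closed disc over $\bar y$, and (S3) applies.
\end{proof}

\begin{lemma}\label{lem: charts}
Let $\xi=(z,P)\in S$ and $0<r<1$. Let $x$ be a function near $\xi$ with $|x(z)|=1$, such that $\wt x$ is a uniformizer at $P$ of the residue field of a level, and $\eps_z(x)<r$. Then $\xi$ has arbitrarily small affinoid neighborhoods $U$ with an approximation $\varphi:U\to Y_\rho$ such that $\varphi^*T=x$ and $Y_\rho\subset G_r$. Here $\rho<1$ can be taken arbitrarily close to $1$.
\end{lemma}
\begin{proof}
Let $\Spec B$ be a neighborhood of $P$ in the residue curve on which $T=\wt x$ is \'etale and has no other zero. The ring $\cO^+_{S,\xi}$ is henselian along $k^{\circ\circ}$, and its quotient is the valuation ring of $P$ in $\wt{\sH(z)}$. So the inclusion of $B$ in this valuation ring lifts, with $T\mapsto x$, to a morphism $\varphi:U'\to Y_0$ on an affinoid neighborhood $U'$ of $\xi$. By Theorem \ref{thm: residue fields} we may assume $\varphi^{-1}(y_0)=\{z\}$.

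The finite set $\varphi(\partial U')$ contains neither $y_0$ nor $\varphi(\xi)$, and $G_r$ contains both. These two points form the intersection of the sets $Y_\rho$, as $\Spec B$ shrinks and $\rho\to1$. By compactness of the constructible topology, some $Y_\rho$ with $r<\rho<1$ lies in $G_r$ and misses $\varphi(\partial U')$. Put $U=\varphi^{-1}(Y_\rho)$ and apply Lemma \ref{lem: good locus}(1) and (2).
\end{proof}

\begin{cor}\label{cor: continuity}
In Lemma \ref{lem: charts}, let $V$ be a quasi-compact open set on which $x$ is defined, and suppose that $\xi$ is the only point of $V$ with $|x|=1^-$. For every $\sigma<1$ close to $1$, exactly one point $z_\sigma\in V$ is mapped by $x$ to $\eta_{0,\sigma}$. The residue extension is purely inseparable, and $\eps_{z_\sigma}(x)\le(r/\sigma)^{1/2}$.
\end{cor}
\begin{proof}
Take $U\subset V$ as in the lemma. By compactness of the constructible topology, $U$ contains $V\cap\{\sigma\le|x|<1\}$ for $\sigma$ close to $1$. Now use Lemma \ref{lem: good locus}(2).
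\end{proof}

\subsection{Gluing along circles}

A \emph{circle} in an elementary curve $Y$ is a subset $\Gamma=\{|T-c|=\sigma\}$ of a residue disc, with $0<\sigma<1$. It has an inside, the closed disc $D(c,\sigma)$, and an outside, the complement in $Y_0$ of the corresponding open disc. Finitely many disjoint circles, none through a boundary vertex, cut $Y$ into affinoid \emph{pieces} $Y_i$. Each circle is the intersection of an outer piece and an inner piece. The next lemma is a form of the usual Birkhoff factorization.

\begin{lemma}\label{lem: welding}
For each of these circles $\Gamma$, let $g_\Gamma\in\cO(\Gamma)$ be such that $|g_\Gamma-T|$ is less than the radius of $\Gamma$, and regard $g_\Gamma$ as an automorphism of $\Gamma$. Then there are $a_i\in\cO(Y_i)$ such that $|a_i-T|\le\max_\Gamma|g_\Gamma-T|$ and $a_\out=a_\inn\circ g_\Gamma$ on each $\Gamma$.
\end{lemma}
\begin{proof}
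Consider the maps $d,d_g:\bigoplus\cO(Y_i)\to\bigoplus\cO(\Gamma)$ given by $a_\out-a_\inn$ and $a_\out-a_\inn\circ g_\Gamma$. The operator $d-d_g$ has norm less than $1$.

We construct a section $s$ of $d$ of norm at most $1$. Fix $\Gamma$, and choose $b\in\Frac B$ whose only pole on $\Spec B$ is a simple pole at the point below $\Gamma$. Then $1/b$ is a coordinate on that residue disc. Let $w$ be the translate of $1/b$ that vanishes at the center $c$. Write $h\in\cO(\Gamma)$ as $h_++h_-$, by separating the nonnegative and the negative powers of $w$. Then $h_+$ extends to the inside and $h_-$ to the outside, both with norm at most $|h|$. Let $s(h)$ be $h_-$ on the pieces outside $\Gamma$ and $-h_+$ on the pieces inside.

It follows that $d_gs$ is an isometric automorphism. Take $(a_i)=T-s(d_gs)^{-1}d_gT$.
\end{proof}

\section{Deperfection of smooth perfectoid curves}\label{sec: deperfection}

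\subsection{Discs}

\begin{thm}\label{thm: disc}
Every cell is isomorphic to the perfectoid closed unit disc.
\end{thm}

\subsubsection{}
Let $V$ be a cell with boundary point $(z,\infty)$, and let $K$ be a level of $\sH(z)$. Define $\eps(V)$ as the infimum of $\eps_z(\tau)$ over those $\tau\in\cO(V)^\circ$ for which $\wt K=\wt k(\wt\tau)$. If there is no such $\tau$, put $\eps(V)=1$. Each such $\tau$ is an approximation by the unit disc. By Lemmas \ref{lem: approximation} and \ref{lem: limit}, it suffices to prove that $\eps(U)=0$ for every cell $U$.

Fix $U$ and a nonconstant $t\in\cO(U)$. Let $\cD$ be the set of connected components of the preimages under $t$ of closed discs of positive radius. Its members are cells, and $U\in\cD$. If a component $V$ of $t^{-1}(D)$ is not $U$, then it is not closed in $U$. So its boundary point lies in $U$ and is mapped outside $D$. It follows that $t$ is nonconstant on each $V\in\cD$, and that $V$ is a component of $t^{-1}(D(V))$, where $D(V)$ is the smallest closed disc containing $t(V)$.

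Let $r(V)$ be the radius of $D(V)$. After an affine change of $t$ that makes $D(V)$ the unit disc, the reduction of $t$ at $z$ has its only pole at $\infty$. Let $d(V)\in\Z[1/p]$ be the order of this pole with respect to $\wt K$. We put
$$
\mu(V)=r(V)\cdot\eps(V)^{d(V)}\le r(V).
$$
Replacing $K$ by $K^p$ raises $\eps(V)$ to the power $p$ and divides $d(V)$ by $p$. So $\mu(V)$ does not depend on the level.

\begin{proof}[Proof of Theorem \ref{thm: disc}]
Suppose that $\mu_0=\mu(U)>0$, and choose a maximal chain in $\{V\in\cD:\mu(V)\ge\mu_0\}$. By spherical completeness, the discs $D(V)$ of the chain intersect in a closed disc of radius at least $\mu_0$. We change $t$ affinely, and rescale $\mu_0$, so that this is the unit disc. The intersection of the compact connected spaces $\cM(V)$ is $\cM(V_1)$ for a component $V_1$ of $\{|t|\le1\}$. Let $(z,\infty)$ be its boundary point, fix a level $K$ at $z$, and put $d=d(V_1)$.

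For $\sigma\ge1$ let $V_\sigma$ be the component of $\{|t|\le\sigma^d\}$ that contains $V_1$. Call $\sigma$ \emph{admissible} if $V_\sigma$ belongs to the chain and $r(V_\sigma)=\sigma^d$. The admissible numbers have infimum $1$. We will find $V\in\cD$ strictly contained in $V_1$ with $\mu(V)\ge\mu_0$. This contradicts the maximality of the chain.

\smallskip
\emph{Step 1: a function of small defect near $z$.} Choose $0<\delta<1$ with $\delta^{d/2}<\mu_0$. Choose a function $u$ on a Berkovich neighborhood of $z$ in $U$ such that $\wt K=\wt k(\wt u)$, the pole of $\wt u$ is $\infty$, and $\eps_z(u)<\delta$. There is $Q\in k^\circ[T^{1/p^\infty}]$ of degree $d$, with unit leading coefficient, such that $\wt t=\wt Q(\wt u)$. After shrinking the neighborhood, $t-Q(u)$ has spectral norm less than $1$ on it.

For a nonempty finite set $\Xi\subset k^\circ$ with distinct reductions, put
$$
M(r,\sigma)=\{s\in V_\sigma:|t(s)-b|\ge r\text{ for all }b\in\Xi\}.
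$$
By Lemma \ref{lem: boundary}(2), $z$ is the only point of $V_1$ over $\eta_{0,1}$. By compactness, we can therefore choose $\Xi$, $r_0<1$ and $\sigma_0>1$ so that $M_0=M(r_0,\sigma_0)$ lies in our neighborhood and $V_{\sigma_0}\cap\{|t|\le1\}=V_1$.

Let $c_1,\dots,c_m\in k^\circ$ lift the distinct roots of the $\wt Q-\wt b$, for $b\in\Xi$. Let $b_j$ be the corresponding element of $\Xi$, and let $d_j\in(0,d]$ be the multiplicity of the root. On $M_0$ we have $|u|\le\sigma_0$. Taking $r_0$ and $\sigma_0$ closer to $1$, we obtain at all points of $M_0$
\begin{equation}\label{eq: t and u}
|t-b|=\prod_{j:\,b_j=b}|u-c_j|^{d_j}\qquad(b\in\Xi).
\end{equation}

\emph{Step 2: the smaller cells.} Fix $r\in(r_0,1)$ close to $1$, and put $\rho_j=r^{1/d_j}$, so that $\rho_j>\delta$. Apply Corollary \ref{cor: continuity} to $u-c_j$ on $M_0$. There is a unique $z_j\in M_0$ with $u(z_j)=\eta_{c_j,\rho_j}$. The field $\sH(z_j)$ has a level $K_j$ with the same residue field as $\sH(\eta_{c_j,\rho_j})$, and
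$$
\dist(u,K_j)\le(\delta\rho_j)^{1/2}.
$$
By \eqref{eq: t and u}, the points of $V_1$ with $|t-b|=r^+$ are the points $(z_j,\infty)$ with $b_j=b$, where $|u-c_j|=\rho_j^+$. Each component of $V_1\cap\{|t-b|\le r\}$ is a cell and so has one boundary point. These components are therefore cells $V^j\in\cD$ with boundary vertices $z_j$. They satisfy $r(V^j)=r$, and $d(V^j)=d_j$ for the level $K_j$.

In the same way, $\Gamma'_j=M_0\cap\{|u-c_j|=\rho_j\}$ is an affinoid whose only boundary points are the two specializations of $z_j$ with $|u-c_j|=\rho_j^\pm$. So it is connected and lies in $V^j$. After rescaling, $u$ is an approximation of it by the circle $\Gamma_j=\{|T-c_j|=\rho_j\}$.

Let $\sigma<\sigma_0$ be admissible. The cell $V_\sigma$ is covered by $M(r,\sigma)$ and the $V^j$, with overlaps $\Gamma_j'$. The circles $\Gamma_j$ cut $D(0,\sigma)$ into the discs $D_j=D(c_j,\rho_j)$ and an outer piece $X$, and $u$ maps $M(r,\sigma)$ to $X$.

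\smallskip
\emph{Step 3: gluing.} Choose $\theta<1$ with
$$
\theta>\theta_0:=\max\big(\delta^{1/2},\ \max_j\rho_j\,\eps(V^j)\big).
$$
We claim that there are a morphism $\tau_j:V^j\to D_j$ and a function $g_j\in\cO(\Gamma_j)$ with
\begin{equation}\label{eq: transition}
|g_j-T|<\rho_j,\qquad|\tau_j-g_j(u)|<\theta\quad\text{on }\Gamma_j'.
\end{equation}
If $\eps(V^j)=1$, take $\tau_j=c_j$ and $g_j=T$. Otherwise, an affine change of a function that nearly realizes $\eps(V^j)$ gives $\tau_j$ with $|(\tau_j-u)(z_j)|<\rho_j$ and $\dist(\tau_j,K_j)<\min(\theta,\rho_j)$. Lemma \ref{lem: approximation} on $\Gamma_j'$ gives $g_j$ with $|\tau_j-g_j(u)|<\min(\theta,\rho_j)$. This proves the claim.

Lemma \ref{lem: welding} gives $a\in\cO(X)$ and $a_j\in\cO(D_j)$ with $|a-T|<1$ and $a=a_j\circ g_j$ on $\Gamma_j$. We check that $a_j$ is $1$-Lipschitz. Put $m_j=|a_j-a_j(c_j)|$, which we may assume nonzero. Then $|a_j\circ g_j-a_j|<m_j$. So the part of the Laurent series of $a$ on $\Gamma_j$ with positive exponents has norm $m_j$. This series is bounded by $1$ on $\rho_j\le|T-c_j|<1$. Hence $m_j\le\rho_j$, as required.

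By \eqref{eq: transition} we now have $|a(u)-a_j(\tau_j)|<\theta$ on $\Gamma'_j$. So (S5) gives $\tau\in\cO(V_\sigma)$ with $|\tau-a(u)|<\theta$ on $M(r,\sigma)$.

\smallskip
\emph{Step 4: conclusion.} The function $u$ maps the boundary vertex $z_\sigma$ of $V_\sigma$ to $\eta_{0,\sigma}$. For $\sigma$ close to $1$, the residue extension is purely inseparable and $\eps_{z_\sigma}(u)\le(\sigma\delta)^{1/2}$. This is clear if $\sigma=1$, and otherwise it is Corollary \ref{cor: continuity} for $1/u$ on $M_0\cap\{|u|\ge1\}$. For the corresponding level, $d(V_\sigma)=d$ by \eqref{eq: t and u}.

We have $|(\tau-u)(z_\sigma)|<1\le\sigma$, and (H) gives $\eps_{z_\sigma}(a(u))\le(\sigma\delta)^{1/2}$. Letting $\theta\to\theta_0$, we get $\eps(V_\sigma)\le\max((\sigma\delta)^{1/2},\theta_0)$. Since $d_j\le d$, we have $(\rho_j\eps(V^j))^d\le(\rho_j\eps(V^j))^{d_j}=\mu(V^j)$. Therefore
$$
\mu_0\le\mu(V_\sigma)\le\sigma^d\max\big((\sigma\delta)^{d/2},\ \max_j\mu(V^j)\big).
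$$
The cells $V^j$ do not depend on $\sigma$. Taking the infimum over admissible $\sigma$ gives $\mu(V^j)\ge\mu_0$ for some $j$. This is the required contradiction.
\end{proof}

\subsection{Local deperfections}

\begin{thm}\label{thm: local}
Every point of $S$ has an open neighborhood isomorphic to $Y^\perf$, for an elementary curve $Y$.
\end{thm}
\begin{proof}
For classical points this follows from Lemma \ref{lem: cells}(2) and Theorem \ref{thm: disc}. Every other rank one point has a rank two specialization in $S$, by Lemma \ref{lem: cells}(1). So it suffices to treat a point $\xi$ of rank two.

Apply Lemma \ref{lem: charts} with $r=1/16$. We obtain an approximation $\varphi:U\to Y=Y_\rho$ with $1/2<\rho<1$ and $Y\subset G_r$. Put $x=\varphi^*T$. Each type 2 point $y\in Y$ of radius greater than $1/2$ has a unique preimage $z_y$. It has a level $K_y$ with residue field $\wt{\sH(y)}$, and $\dist(x,K_y)\le1/4$.

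Fix $0<\delta<1/6$. We will construct $f\in R$ with
\begin{equation}\label{eq: goal}
|f-x|\le1/3,\qquad\dist(f,K_{y_i})\le2\delta\quad(i=0,1).
\end{equation}
Then $\varphi_f$ is an approximation of defect at most $4\delta$, with the same levels as $\varphi$. The theorem follows from Lemmas \ref{lem: limit} and \ref{lem: approximation}.

\smallskip
\emph{Step 1: local functions.} We cut $Y$ into pieces $Y_i$, along circles of radii greater than $1/2$, so that there are $u_i\in\cO(\varphi^{-1}Y_i)$ with
\begin{equation}\label{eq: pieces}
|u_i-x|\le1/3,\qquad\dist(u_i,K_y)\le\delta\quad\text{for each boundary vertex $y$ of $Y_i$}.
\end{equation}
The curve $Y$ retracts onto the segment $I=[y_1,y_0]$. For $y\in I$, choose a function $u$ on a Berkovich neighborhood of $z_y$ with $|u-x|\le1/3$ and $\dist(u,K_y)<\delta^2/4$. This neighborhood contains $\varphi^{-1}W_y$, where $W_y$ is the part of $Y$ over a closed interval $J_y$, with finitely many open discs removed. Here $J_y$ is a neighborhood of $y$ in $I$ that contains no endpoint of $I$ other than $y$, and the discs lie in distinct directions at $y$ leading away from $I$.

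Apply Corollary \ref{cor: continuity}, with $\delta^2/2$ in place of $r$, to these finitely many directions and to those along $I$. The function to use is a rescaling of $u-c$ or of $1/u$; at $y_0$ one first discards the other residue discs on which $T-c$ vanishes. We find that $\dist(u,K_{y'})\le\delta$ for all $y'$ on initial segments in these directions. Shrink $J_y$ and enlarge the removed discs, so that this bound holds on $J_y$ and at the Gauss points bounding the removed discs, and so that their radii exceed $1/2$.

Finitely many of the $J_y$ have interiors that cover $I$. Subdivide $I$, at points other than these $y$, into closed intervals each assigned to a $J_y$ that contains it. Cut $Y$ along the circles $\{|T|=\sigma\}$ over the subdivision points. When an interval contains its assigned point $y$, cut also along the circles that bound the discs removed from $W_y$.

On a piece contained in its $W_y$ we use the function $u$ above. Every other piece is a closed disc $D$ of radius greater than $1/2$, say with Gauss point $y'$. By Lemma \ref{lem: good locus}(1), $\varphi^{-1}D$ is a cell. By Theorem \ref{thm: disc} it has an approximation of defect zero with level $K_{y'}$. Lemma \ref{lem: approximation} then gives a function on $\varphi^{-1}D$ that lies in $K_{y'}$ and is within $1/4$ of $x$. This proves \eqref{eq: pieces}.

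\smallskip
\emph{Step 2: gluing.} The morphism $\varphi_{u_i}$ maps $\varphi^{-1}Y_i$ to $Y_i$, because $1/3$ is less than all the radii. Let $\Gamma$ be one of the circles. Its preimage is connected by Lemma \ref{lem: good locus}(1). After rescaling, $u_\out:\varphi^{-1}\Gamma\to\Gamma$ is an approximation. By Lemma \ref{lem: approximation} there is $g_\Gamma\in\cO(\Gamma)$ with
$$
|u_\inn-g_\Gamma(u_\out)|\le\delta,
$$
and consequently $|g_\Gamma-T|\le1/3$.

Let $a_i$ be given by Lemma \ref{lem: welding}, and put $f_i=\varphi_{u_i}^*a_i$. Since $|a_i-T|\le1/3$, we have $|f_i-x|\le1/3$, and $a_i$ is $1$-Lipschitz on each circle. Thus $|f_\out-f_\inn|\le\delta$ on $\varphi^{-1}\Gamma$. By (H) and \eqref{eq: pieces}, $\dist(f_i,K_y)\le2\delta$ at the boundary vertices $y$ of $Y_i$. Finally (S5) gives $f\in R$ with $|f-f_i|<2\delta$ for all $i$. It satisfies \eqref{eq: goal}.
\end{proof}

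\subsection{Global deperfections}\label{ssec: global}

We no longer assume that $k$ is large.

\begin{defn}
A \emph{deperfection} of an open subspace $V\subset S$ is a subsheaf of $k$-algebras $\cA\subset\cO_V$ which makes $V$ a smooth rigid curve with completed perfection $(V,\cO_V)$.
\end{defn}

Deperfections form a sheaf on $S$, on which $n\in\Z$ acts by $\cA\mapsto\cA^{p^n}$. A connected, separated, quasi-compact smooth rigid curve is affinoid or projective \cite{FM}. So a deperfection of an affinoid $\Spa(R,R^+)$ is given by an affinoid algebra $A\subset R$ with $A^\perf=R$.

\begin{thm}\label{thm: torsor}
On every smooth perfectoid curve, the sheaf of deperfections is a $\Z$-torsor for the analytic topology.
\end{thm}

\begin{lemma}\label{lem: torsor large}
Theorem \ref{thm: torsor} is true when $k$ is large.
\end{lemma}
\begin{proof}
By Theorem \ref{thm: local}, the open sets $U=Y^\perf$ with $Y$ elementary form a basis. We must show that every deperfection $A'$ of such a $U$ is $A^{p^n}$ for a unique $n$, where $A=\cO(Y)$. The completed residue field of $A'$ at $y_0$ is a level. By Lemma \ref{lem: levels}, exactly one Frobenius twist of $A'$ has level $\sH(y_0)$, and we replace $A'$ by this twist.

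Since $T$ is \'etale, $A^{1/q}=\bigoplus AT^\alpha$, with $\alpha\in[0,1)\cap q^{-1}\Z$. This sum is orthogonal at each boundary vertex. So every $f\in R$ is a convergent sum $\sum f_\alpha T^\alpha$ with $f_\alpha\in A$. If the value of $f$ at $y_0$ lies in $\sH(y_0)$, then for $\alpha\neq0$ the function $f_\alpha$ vanishes at $y_0$, hence identically. Therefore $A'\subset A$.

The reduction $\wt A$ is integral over $\wt A'$, because both algebras have perfection $R$. So $A$ is finite over $A'$ \cite[6.3.5]{BGR}. Its degree is the local degree at $y_0$, which is one. As $A'$ is normal, $A'=A$.
\end{proof}

For the rest of the proof fix a large extension $k'$ of $k$. We use two facts about extension of scalars. The tensor norm on the product of two complete extensions of the algebraically closed field $k$ is multiplicative \cite[Corollaire 3.14]{Poi}. Every element of $R\ct k'$ is a convergent sum $\sum f_i\otimes e_i$, where $(e_i)$ is a $\frac12$-orthogonal sequence in $k'$ with $e_0=1$ \cite[2.7.2]{BGR}; the same holds for any Banach space in place of $R$.

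\begin{lemma}\label{lem: no loops}
Every point of $S$ has a connected affinoid neighborhood $U$ such that $U_{k'}$ has a deperfection.
\end{lemma}
\begin{proof}
Take an affinoid $U$ containing the point, and let $s$ be its rank one generization. The torsor of Lemma \ref{lem: torsor large} is trivial on the closure of each rank one point of $U_{k'}$, hence on a Berkovich neighborhood of it. So it is a topological covering of $\cM(U_{k'})$. Moreover this compact space is locally a Berkovich curve, and therefore consists of a finite graph with trees attached \cite{Duc}.

The fiber $\Phi=\cM(\sH(s)\ct k')$ is closed and connected, so it has the homotopy type of a finite graph. If it is not simply connected, it has a connected topological $\Lambda$-torsor. By (S4) this torsor comes from a cyclic field extension $E$ of $\sH(s)$. But the tensor norm is a point of $\cM(E\ct k')$ fixed by the Galois group, whereas the action on a topological torsor is free. So $\Phi$ is simply connected.

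The covering is thus trivial over $\Phi$, and hence over a neighborhood of $\Phi$. That neighborhood contains the preimage of a neighborhood of $s$ in $\cM(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torsor}]
A deperfection $A\subset R$ equals $R\cap(A\ct k')$. So local uniqueness up to Frobenius follows from Lemma \ref{lem: torsor large}. For existence, let $U$ be as in Lemma \ref{lem: no loops}, let $A'\subset R'=R\ct k'$ be a deperfection, and put $A=R\cap A'$.

\smallskip
\emph{Step 1: $A'=A\ct k'$.} Embed $k'\ct_kk'$ isometrically in a large field $k''$, and let $j_1,j_2:k'\to k''$ be the two inclusions. The base changes $A_1'$ and $A_2'$ of $A'$ are deperfections of the connected space $U_{k''}$, so they differ by a power of Frobenius. We show that they are equal.

Fix a nonconstant $t\in R$, and let $D(c,|a|)$ be the smallest disc containing $t(U_{k'})$. Add up the orders of the poles of the reduction of $(t-c)/a$ at the boundary points, computed in the levels given by $A'$. The sum is positive by Lemma \ref{lem: boundary}(2). It is unchanged by extension of scalars, so it is the same for $A_1'$ and $A_2'$. A Frobenius twist divides it by $p$. Hence $A_1'=A_2'$.

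Let $f=\sum f_i\otimes e_i\in A'$, and write $\bar f_i$ for the class of $f_i$ in $R'/A'$. Since $j_1(f)\in A'_2$, the sum $\sum\bar f_i\otimes j_1(e_i)$ vanishes in $(R'/A')\ct_{k',j_2}k''$. The $j_1(e_i)$ are $\frac12$-orthogonal over $j_2(k')$. So every $f_i$ lies in $A$, and $A'=A\ct k'$. It follows that $R=A^\perf$, since the quotient vanishes after extension to $k'$.

\smallskip
\emph{Step 2: $A$ is affinoid.} By Lemma \ref{lem: boundary}(1), $U_{k'}=\Spa(R',R'^\circ)$. By the definition of base change, $\wt R'$ is therefore integral over the $\wt k'$-algebra generated by the image of $R^+$. Each element of $R^+$ has a $q$-th power that is congruent modulo $R^{\circ\circ}$ to an element of $A^\circ$. As $\wt A'$ is finitely generated, there are $a_1,\dots,a_n\in A^\circ$ such that $\wt A'$ is finite over $\wt k'[\wt a_1,\dots,\wt a_n]$. By \cite[6.3.5]{BGR}, $A'$ is finite over $k'\langle X_1,\dots,X_n\rangle$, where $X_i\mapsto a_i$.

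A small perturbation of a set of module generators still generates. So we may take the generators in $A\otimes k'$, and then in $A$. The resulting map $k\langle X\rangle^m\to A$ becomes surjective over $k'$. It is therefore surjective, as one sees by taking the coefficient of $e_0$ in a preimage.

Thus $A$ is affinoid. It is smooth of dimension one because $A'$ is. Finally $U=\Spa(R,R^\circ)$, because $U_{k'}\to U$ is surjective and $R^\circ\subset R'^\circ$.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{thm: main}]
Cohomological smoothness depends only on the tilt, so Theorem \ref{thm: torsor} with $k=C^\flat$ shows that (1) implies (4). A smooth rigid curve is locally \'etale over the closed disc. Passing to perfections and untilting \cite{Perf}, we see that (4) implies (3). The perfectoid disc and separated \'etale maps are cohomologically smooth for all $\ell\ne p$, and for separated maps this property is local on the source \cite[Sections 23 and 24]{Dia}. So (3) implies (2), which implies (1).

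The total space of the torsor of deperfections of $S^\flat$ carries a tautological deperfection $Y$. The generator of $\Z$ takes $\cO_Y$ to $\cO_Y^p$, which is the structure sheaf of the Frobenius twist of $Y$. The sections of the torsor are the deperfections of $S^\flat$. This proves the remaining assertions.
\end{proof}

We end with a consequence for quasi-compact curves and an example of a nontrivial torsor.

\begin{cor}\label{cor: genus zero}
Let $S$ be connected and quasi-compact, and satisfy the conditions of Theorem \ref{thm: main}. If $\cM(S)$ is simply connected, then $S^\flat$ is the perfection of a smooth affinoid or projective curve. If $H^1(S,\F_\ell)=0$, then $S$ is the perfectoid closed disc or the perfectoid projective line over $C$.
\end{cor}
\begin{proof}
In the first case the torsor of deperfections is trivial, and \cite{FM} applies. In the second case, $\cM(S)$ has the homotopy type of a finite graph, as in Lemma \ref{lem: no loops}. It has no connected $\F_\ell$-torsor, so it is simply connected. The resulting rigid curve has $H^1=0$, so it is the closed disc or the projective line. The assertion follows by untilting.
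\end{proof}

\begin{exa}\label{exa: mirror}
The $k$-automorphism $T\mapsto T^p$ generates a free and properly discontinuous action of $\Z$ on the perfection of $\{0<|T|<1\}$. The quotient is a proper smooth perfectoid curve, the base change to $k$ of the space $\mathrm{Div}^1$ of \cite{FS} for the field $\F_p((T))$. Since the automorphism takes $\cO$ to $\cO^p$, the torsor of deperfections is the punctured disc itself. So this curve is not the perfection of any smooth rigid curve.
\end{exa}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax. Zeros of polynomials over local fields---the Galois action. \emph{Journal of Algebra}, 15:417--428, 1970.

\bibitem{Boj} V. Bojkovi\'c. Canonical factorizations of morphisms of Berkovich curves. arXiv preprint, 2019.

\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert. \emph{Non-Archimedean Analysis}. Springer-Verlag, 1984.

\bibitem{BT} U. Brezner and M. Temkin. Lifting problem for minimally wild covers of Berkovich curves. arXiv:1709.10416.

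\bibitem{Duc} A. Ducros. La structure des courbes analytiques. arXiv:2405.10619.

\bibitem{FS} L. Fargues and P. Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{FM} J. Fresnel and M. Matignon. Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique. \emph{Annali di Matematica Pura ed Applicata}, 145:159--210, 1986.

\bibitem{IW} A. B. Ivanov and J. Weinstein. The smooth locus in infinite-level Rapoport--Zink spaces. arXiv:1903.04588.

\bibitem{Ked} K. S. Kedlaya. Automorphisms of perfect power series rings. arXiv:1602.09051.

\bibitem{KT} K. S. Kedlaya and M. Temkin. Endomorphisms of power series fields and residue fields of Fargues--Fontaine curves. arXiv:1506.00742.

\bibitem{Poi} J. Poineau. Les espaces de Berkovich sont ang\'eliques. \emph{Bulletin de la Soci\'et\'e Math\'ematique de France}, 141:267--297, 2013.

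\bibitem{Scholl} A. J. Scholl. Higher fields of norms and $(\varphi,\Gamma)$-modules. \emph{Documenta Mathematica}, Extra Volume Coates, pages 685--709, 2006.

\bibitem{Perf} P. Scholze. Perfectoid spaces. \emph{Publications Math\'ematiques de l'IH\'ES}, 116:245--313, 2012.

\bibitem{Dia} P. Scholze. \'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem{TeSt} M. Temkin. Stable modification of relative curves. \emph{Journal of Algebraic Geometry}, 19:603--677, 2010.

\bibitem{TeMu} M. Temkin. Metric uniformization of morphisms of Berkovich curves. \emph{Advances in Mathematics}, 317:438--472, 2017.

\bibitem{Vez} A. Vezzani. Rigid cohomology via the tilting equivalence. arXiv:1611.05647.

\bibitem{Win} J.-P. Wintenberger. Le corps des normes de certaines extensions infinies de corps locaux; applications. \emph{Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, 16:59--89, 1983.

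\end{thebibliography}

\end{document}
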